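\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Gk}{G^{(k)}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Sharp thresholds for Ramsey properties of random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a strictly $k$-balanced $k$-uniform hypergraph with at least three edges. We prove that the property $\Gk(n,p)\to(F,F)$ has a sharp threshold if and only if no Ramsey hypergraph of bounded size appears at the threshold. Our argument shows that the threshold for complete hypergraphs is sharp in every uniformity and for any number of colours. In the asymmetric setting we prove, under a balancedness condition, that the $0$-statement of the hypergraph Kohayakawa--Kreuter conjecture implies sharpness.
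\end{abstract}

\maketitle

\section{Introduction}

Let $G,F_1,\dotsc,F_r$ be $k$-uniform hypergraphs, or \emph{$k$-graphs}. A colouring of the edges of $G$ with colours from $[r]$ is \emph{good} if no colour $i$ contains a copy of $F_i$. When there is no good colouring, we say that $G$ is \emph{Ramsey} and write
\[
  G\to(F_1,\dotsc,F_r).
\]
We consider this property in the binomial random $k$-graph $\Gk(n,p)$, for fixed nonempty $F_1,\dotsc,F_r$ without isolated vertices. Let $\hat p=\hat p(n)$ be the value of $p$ at which it has probability $1/2$. The threshold is \emph{sharp} if, for every $\gamma>0$, the probability tends to $0$ at $(1-\gamma)\hat p$ and to $1$ at $(1+\gamma)\hat p$.

The expected order of $\hat p$ is given by a density parameter. Put $d_k(J):=(e_J-1)/(v_J-k)$ if $v_J>k$ and $d_k(J):=1/k$ if $J$ is a single edge, and let $m_k(F)$ be the maximum of $d_k(J)$ over all nonempty $J\subseteq F$. If only $J=F$ attains the maximum, then $F$ is \emph{strictly $k$-balanced}. We always assume that $m_k(F_1)\ge\dotsb\ge m_k(F_r)$, and we write
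\begin{equation}\label{eq:m}
  \mu:=m_k(F_2)\qquad\text{and}\qquad
  m:=\max\left\{\frac{e_J}{v_J-k+1/\mu}: J\subseteq F_1,\ e_J\ge1\right\}.
\end{equation}
Then $m\ge\mu$, with equality precisely when $m_k(F_1)=\mu$. R\"odl and Ruci\'nski~\cite{RR} showed that $\hat p=\Theta(n^{-1/m})$ when $F_1=\dotsb=F_r$ is a graph containing a cycle, and Kohayakawa and Kreuter~\cite{KK} conjectured the same for unequal graphs. The upper bound, called the \emph{$1$-statement}, is known in all uniformities.

\begin{thm}[\cite{CG,FRS,MNS}]\label{thm:one}
If $F_1=\dotsb=F_r$ has a vertex of degree at least two, or if $\mu>1$, then $\hat p=O(n^{-1/m})$.
\end{thm}

The symmetric case is due to Friedgut, R\"odl, and Schacht~\cite{FRS} and to Conlon and Gowers~\cite{CG}. The asymmetric case is the theorem of Mousset, Nenadov, and Samotij~\cite{MNS}, who write the proof for graphs and note in their last section that it carries over to hypergraphs; see also~\cite{GNPSST}.

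The \emph{$0$-statement} asserts that $\Gk(n,cn^{-1/m})$ is a.a.s.\ not Ramsey, for some $c>0$. For graphs with $\mu>1$, its proof was completed by Christoph, Martinsson, Steiner, and Wigderson~\cite{CMSW}, following~\cite{BHH,KSW}. For hypergraphs it can fail~\cite{GNPSST}. It holds for complete hypergraphs, by a result of Nenadov, Person, \v{S}kori\'c, and Steger~\cite{NPSS}, and for a large class of asymmetric pairs~\cite{BHH}.

Sharpness has been harder to establish. Friedgut and Krivelevich~\cite{FK} treated trees, and Friedgut, R\"odl, Ruci\'nski, and Tetali~\cite{FRRT} the triangle in two colours. Schacht and Schulenburg~\cite{SS}, building on~\cite{FHPS}, extended the latter result to strictly $2$-balanced, nearly bipartite graphs. Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS} then allowed any number of colours and any strictly $2$-balanced graph that is \emph{collapsible}, a homomorphism condition satisfied by cliques and cycles. Their general framework assumes a `rainbow star-constellation property', which does not always hold. For colourings of vertices, sharp thresholds in hypergraphs were obtained recently by Hancock, Hyde, and Kupperschmitt~\cite{HHK}. For colourings of edges with $k\ge3$, we know of no earlier sharp threshold theorem, even for $K_4^{(3)}$ in two colours; see~\cite{Conlon} for a recent survey.

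There is one evident obstruction to sharpness: a fixed Ramsey $k$-graph may appear at the threshold with probability bounded away from zero. Our first result says that, for strictly balanced hypergraphs in two colours, there is no other. It does not require knowing where the threshold is.

\begin{thm}\label{thm:sym}
Let $k,r\ge2$ and let $F_1=\dotsb=F_r=F$ be a strictly $k$-balanced $k$-graph with at least three edges. If the threshold is not sharp, then there is a $k$-graph $B$ such that
\[
  B\to(F,F)\qquad\text{and}\qquad\limsup_{n\to\infty}\Pr\big(B\subseteq \Gk(n,\hat p)\big)>0.
\]
For $r=2$, the converse holds as well.
\end{thm}

\begin{cor}\label{cor:main}
For all $k,r\ge2$, the threshold for $\Gk(n,p)\to(F,\dotsc,F)$ is sharp if
\begin{enumerate}[label=(\roman*)]
\item $F$ is a complete $k$-graph with more than $k$ vertices, or
\item $F$ is strictly $k$-balanced, is regular of degree at least two, and has more than $2k$ vertices.
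\end{enumerate}
\end{cor}

Part~(ii) covers, for example, the Fano plane and all tight cycles of length greater than $2k$.

Our second result allows the $F_i$ to be different and does not ask for strict balancedness. Call a subgraph $J\subseteq F_1$ \emph{tight} if it attains the maximum in~\eqref{eq:m}, and call $F_1$ \emph{$F_2$-balanced} if each of its edges lies in a tight subgraph. This is $(w,F_2)$-balancedness in the sense of~\cite{MNS}, with $w\equiv1$. It is automatic when $m=\mu$, since single edges are then tight.

If $m_k(F_i)=\mu$, the \emph{cores} of $F_i$ are its subgraphs $J$ with $m_k(J)=\mu$. If $m_k(F_1)>\mu$, the cores of $F_1$ are its tight subgraphs. Two distinct colours $a,b$ form a \emph{leading pair} if $m_k(F_a)=m_k(F_1)$ and $m_k(F_b)=\mu$. A $k$-graph \emph{splits} if, for every leading pair, its edges can be coloured with $a$ and $b$ so that neither colour $i\in\{a,b\}$ contains a core of $F_i$. A $k$-graph that splits is not Ramsey.

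\begin{thm}\label{thm:asym}
Let $k,r\ge2$. Suppose that $\mu>1$, that $F_1$ is $F_2$-balanced, and that $\Gk(n,c_0n^{-1/m})$ a.a.s.\ splits for some $c_0>0$. Then there is a function $c(n)=\Theta(1)$ such that, for every $\gamma>0$,
\[
  \lim_{n\to\infty}\Pr\big(\Gk(n,p)\to(F_1,\dotsc,F_r)\big)=
  \begin{cases}
    0&\text{if }p\le(1-\gamma)c(n)n^{-1/m},\\
    1&\text{if }p\ge(1+\gamma)c(n)n^{-1/m}.
  \end{cases}
\]
\end{thm}

Suppose that $r=2$ and that each of $F_1,F_2$ is its own only core. Then splitting is the same as not being Ramsey. For such pairs with $\mu>1$, the Kohayakawa--Kreuter threshold is therefore sharp \emph{whenever} its $0$-statement is true.

\section{Preliminaries}

We write $K_Y$ for the complete $k$-graph on $Y$ and identify a $k$-graph with its edge set.

\subsection{Boosters}

We use Bourgain's sharp threshold criterion in the following form.

\begin{thm}[\cite{Bourgain}; see also {\cite[Section~10.5]{OD}}]\label{thm:bourgain}
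For all $\alpha,C>0$, there are positive $\xi$ and $p_0$ with the following property. Let $\mathcal P$ be an increasing family of subsets of a finite set $X$, let $X_p$ be the $p$-random subset of $X$, and put $P(p):=\Pr(X_p\in\mathcal P)$. If $p\le p_0$, $\alpha\le P(p)\le1-\alpha$, and $pP'(p)\le C$, then, with probability at least $\xi$, the set $X_p$ contains a set $B$ of size at most $1/\xi$ such that $\Pr(X_p\cup B\in\mathcal P)\ge P(p)+\xi$, where this last probability is computed with $B$ held fixed.
\end{thm}

\subsection{Hypergraph containers}

The next lemma follows from the container theorems of~\cite{BMS,ST}; see~\cite[Section~9]{ST}. When $J$ is a single edge, the complement of $\mathcal C$ serves as the only container.

\begin{lemma}\label{lem:containers}
Let $J$ be a nonempty $k$-graph and let $\zeta>0$. For every family $\mathcal C$ of copies of $J$ in $K_{[n]}$, there is a collection of $\exp\big(O_{J,\zeta}(n^{k-1/m_k(J)}\log n)\big)$ \emph{containers} $A\subseteq K_{[n]}$, each including at most $\zeta n^{v_J}$ members of $\mathcal C$, such that every $k$-graph on $[n]$ that includes no member of $\mathcal C$ lies in some container.
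\end{lemma}

\subsection{Edge-disjoint copies}

Part~(i) below uses the deletion argument of~\cite{RR}, and part~(ii) is the inequality of Erd\H{o}s and Tetali~\cite{ET}.

\begin{lemma}\label{lem:disjoint}
Let $G'\sim\Gk(n,q)$.
\begin{enumerate}[label=(\roman*)]
\item For all $F$ and $\delta>0$, there is $c>0$ such that the following holds. Suppose that $S\subseteq K_{[n]}$ contains at least $\delta n^{v_F}$ copies of $F$ and that $\Phi\le n^{v_J}q^{e_J}$ for all nonempty $J\subseteq F$. Then $G'\cap S$ contains at least $c\Phi$ edge-disjoint copies of $F$ with probability at least $1-e^{-c\Phi}$.
\item If the expected number of members of a family of $k$-graphs that lie in $G'$ is $\lambda$, then $G'$ contains $s$ edge-disjoint members with probability at most $(e\lambda/s)^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Janson's inequality~\cite{JLR}, $\Gk(n,q/2)\cap S$ is $F$-free with probability at most $e^{-c'\Phi}$, where $c'=c'(F,\delta)>0$. If $G'\cap S$ has fewer than $c\Phi$ edge-disjoint copies of $F$, then at most $e_Fc\Phi$ edges meet all its copies. Deleting each edge of $G'$ with probability $1/2$ removes all these edges with probability at least $2^{-e_Fc\Phi}$. So the failure probability in~(i) is at most $2^{e_Fc\Phi}e^{-c'\Phi}$, and $c=c'/(2e_F)$ works. In~(ii), the expected number of such $s$-element collections is at most $\lambda^s/s!$.
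\end{proof}

\subsection{Conditional independence}

Let $X=(X_1,\dotsc,X_T)$ and $V$ take finitely many values. Write $\operatorname{dep}(X\mid V)$ for the total variation distance between the conditional law of $X$ given $V$ and the product of its conditional marginals. This is a function of $V$. The chain rule and Pinsker's inequality give
\begin{equation}\label{eq:pinsker}
  \big(\Ex\operatorname{dep}(X\mid V)\big)^2\le\sum_{j=1}^T I\big(X_j;(X_i)_{i\ne j}\mid V\big),
\end{equation}
where $I$ is mutual information. The following is a version for arrays of the pinning lemma of Montanari~\cite{Mon} and Raghavendra and Tan~\cite{RT}.

\begin{lemma}\label{lem:pinning}
Let $t>k$, let $\Lambda$ be a finite set, and let $\theta>0$. There is $w$ such that the following holds for large $n$. For every random array $(X_f)_{f\in K_{[n]}}$ with entries in $\Lambda$, there is a set $W$ of at most $w$ vertices such that $V:=(X_f)_{f\cap W\ne\varnothing}$ and an independent uniformly random $t$-set $Y$ satisfy
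\[
  \Ex\operatorname{dep}\big((X_f)_{f\in K_Y}\mid V\big)\le\theta.
\]
\end{lemma}

\begin{proof}
Choose pairwise disjoint sets $f,W_1,\dotsc,W_s$ uniformly at random, with $|f|=k$ and $|W_j|=t-k$. Let $h_j$ be the average, over this choice, of the entropy of $X_f$ given all entries that meet $W_1\cup\dotsb\cup W_j$. The sequence $h_0,\dotsc,h_s$ is nonincreasing, so $h_j-h_{j+1}\le(\log|\Lambda|)/s$ for some $j$. Put $W:=W_1\cup\dotsb\cup W_j$ and $Y:=f\cup W_{j+1}$. Every $k$-subset of $Y$ other than $f$ meets $W_{j+1}$. Hence, on average,
\[
  I\big(X_f;(X_g)_{g\in K_Y\setminus\{f\}}\mid V\big)\le(\log|\Lambda|)/s.
\]
Fix a $W$ for which this holds on average over $(Y,f)$. Given $W$, the set $Y$ is a uniform $t$-set avoiding $W$, and $f$ is a uniform $k$-subset of $Y$. The lemma follows from~\eqref{eq:pinsker} for large $s$, since only an $o(1)$ fraction of all $t$-sets meet $W$.
\end{proof}

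\section{Proof overview}

Let $G\sim\Gk(n,p)$. If the threshold is not sharp, then Theorem~\ref{thm:bourgain} supplies a fixed $k$-graph $B$ with the following property. With probability bounded away from zero, adding one random copy of $B$ makes $G$ Ramsey, although adding $G'\sim\Gk(n,\eps p)$ is likely to leave it non-Ramsey. Earlier proofs~\cite{FHPS,FKSS,SS} start in the same way. They show that $B$ forces the colours of many potential edges, and then need a structural hypothesis to find copies of $F$ among these.

We avoid such a hypothesis by choosing where to put $B$. Fix a set $Y$ of $t$ vertices, where $t$ is a large constant. The events that the various copies of $B$ inside $Y$ make $G$ Ramsey are increasing and symmetric. By Harris's inequality, they \emph{all} occur with probability bounded away from zero. This is the square-root trick of percolation theory~\cite{CD}. It therefore suffices to show that almost every $t$-set contains \emph{one} harmless copy of $B$, and for this we can use Ramsey's theorem inside $Y$.

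A good colouring of $G\cup G'$ determines a colouring $\sigma$ of $G$ and, as in~\cite{FKSS}, a list of available colours for each $k$-set. We regard these as random objects, their randomness coming from $G'$. Put
\[
  M:=n^{k-1/\mu}.
\]
After we reveal a small amount of information $V$, the lists inside a typical $t$-set become nearly independent. The lists take only $e^{O(M)}$ values, whereas $G'$ contains $\Omega(M)$ edge-disjoint copies of $F_1$, none entirely of colour $1$. Comparing these two quantities, we find in $Y$ a large set on which two colours are each available with conditional probability bounded away from zero. We place $B$ there and colour it with these two colours. By near-independence, some outcome of $\sigma$ is compatible with this colouring.

When $\mu>1$, the information required by Lemma~\ref{lem:pinning} has size $O(n^{k-1})=o(M)$, which we can afford. Hypergraphs with $\mu\le1$ need a different argument. For these we reveal $\sigma$ on a sparse random set of edges and use strict balancedness.

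\section{Random lists}\label{sec:lists}

In this section and the next, $F_1$ is $F_2$-balanced, $\mu>1/k$, and $p=\Theta(n^{-1/m})$. We fix $\eps>0$ and let $G'\sim\Gk(n,\eps p)$. Constants may depend on $\eps$, on $F_1,\dotsc,F_r$, and on the constants in the bounds for $p$. For a $k$-graph $G$ on $[n]$, put
\[
  s(G):=\Pr(G\cup G'\text{ is not Ramsey}).
\]

A colour $a$ is \emph{dominant} if $m_k(F_a)=m_k(F_1)$. For every dominant $a$,
\begin{equation}\label{eq:dominant}
  n^{v_J}p^{e_J}=\Omega(M)\quad\text{for all nonempty }J\subseteq F_a.
\end{equation}
Moreover, each edge of $F_a$ lies in a subgraph $J$ with $n^{v_J}p^{e_J}=O(M)$. If $m=\mu$, take the edge itself; otherwise $a=1$ and we take a tight subgraph. We call such subgraphs \emph{scarce}.

An edge of $G$ is \emph{marked} if it lies in a copy, in $G$, of a tight subgraph of $F_1$. The expected number of marked edges in $\Gk(n,p)$ is $O(M)$. We call $G$ \emph{$K$-admissible} if it has at most $KM$ marked edges and $s(G)\ge1/4$.

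Fix a $K$-admissible $G$, and let $\Pr^*$ be the law of $G'$ conditioned on $G\cup G'$ not being Ramsey. Thus $\Pr^*\le4\Pr$. For each such outcome, fix a good colouring $\chi$ of $G\cup G'$. Obtain a colouring $\sigma$ of $G$ from $\chi$ by giving colour $1$ to all unmarked edges; this normalisation follows~\cite{GNPSST,MNS}. Every edge of a copy of $F_1$ in $G$ is marked, so $\sigma$ is good. It takes at most $r^{KM}$ values.

Let $\mathcal I:=[r]$ if $m=\mu$, and $\mathcal I:=[r]\setminus\{1\}$ otherwise. In the first case all edges are marked, so in both cases
\begin{equation}\label{eq:sub}
  \sigma^{-1}(i)\subseteq\chi^{-1}(i)\quad\text{for all }i\in\mathcal I.
\end{equation}
For $i\in\mathcal I$, let $\cJ_i$ consist of the nonempty subgraphs $J\subseteq F_i$ with $m_k(J)<\mu$ and no isolated vertices. It includes the single edges. A copy of $J\in\cJ_i$ in $K_{[n]}$ is \emph{$i$-closed} if its union with $\sigma^{-1}(i)$ contains a copy of $F_i$.

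\begin{lemma}\label{lem:lists}
For every $\zeta>0$ and all large $n$, there are $k$-graphs $A_i$, $i\in\mathcal I$, determined by $G'$, such that:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} every edge of $G'$ to which $\chi$ gives colour $i\in\mathcal I$ lies in $A_i$;
\item\label{L2} $A_i$ contains no $i$-closed single edge, and at most $\zeta n^{v_J}$ $i$-closed copies of each $J\in\cJ_i$;
\item\label{L3} the tuple $\mathbf A:=(\sigma,(A_i)_{i\in\mathcal I})$ takes at most $\exp\big((K\log r+1)M\big)$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
For each possible $\sigma$, each $i\in\mathcal I$, and each $J\in\cJ_i$, apply Lemma~\ref{lem:containers} to the family of $i$-closed copies of $J$. By~\eqref{eq:sub}, the $k$-graph $G'\cap\chi^{-1}(i)$ includes none of these copies, so it lies in a container. Let $A_i$ be the intersection of these containers over $J\in\cJ_i$. Since $m_k(J)<\mu$, there are only $e^{o(M)}$ choices for the containers once $\sigma$ is given.
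\end{proof}

Fix an integer $z\ge\max_i v_{F_i}$. By Ramsey's theorem, there is $t>k$ such that every colouring of the $k$-subsets of a $t$-set with $2^r$ colours is constant on the $k$-subsets of some $z$-set. Given $\eta>0$ and a function $V$ of $\mathbf A$, define
\[
  C_V(f):=\{i\in\mathcal I:\Pr^*(f\in A_i\mid V)>\eta\}.
\]
It is important that $\eta$ in the next lemma depends on neither $\zeta$ nor $V$.

\begin{lemma}\label{lem:two}
For all $K$ and $\delta>0$, there is $\eta\in(0,1)$ such that the following holds for every $\zeta>0$ and all large $n$. Let $G$ be $K$-admissible and let $V$ be a function of $\mathbf A$ with at most $e^{\eta M}$ values. Then, with probability at least $1-\delta$ over $V$ and a uniformly random $t$-set $Y$, there are a $z$-set $Z\subseteq Y$ and a set $C\subseteq\mathcal I$ such that
\begin{equation}\label{eq:hom}
  C_V(f)=C\ \text{ for all }f\in K_Z\qquad\text{and}\qquad C\not\subseteq\{a\}\ \text{ for all dominant }a.
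\end{equation}
\end{lemma}

\begin{proof}
Put $\delta_1:=\delta/(3rt^z)$. Fix a dominant colour $a$ and let $S:=\{f:C_V(f)\subseteq\{a\}\}$, a function of $V$. We claim that
\begin{equation}\label{eq:few}
  \Pr^*\big(S\text{ contains more than }\delta_1n^{v_{F_a}}\text{ copies of }F_a\big)\le\delta_1+o(1).
\end{equation}
Given this, $S\cap K_Y$ contains a copy of $F_a$ with probability at most $\delta_1+o(1)+\delta_1t^z\le\delta/r$. If this happens for no dominant $a$, then any $z$-set on which $C_V$ is constant satisfies~\eqref{eq:hom}.

By~\eqref{eq:dominant} and Lemma~\ref{lem:disjoint}(i), there is $c=c(\delta_1)>0$ such that, for any fixed $k$-graph with more than $\delta_1n^{v_{F_a}}$ copies of $F_a$, its intersection with $G'$ contains $\lceil cM\rceil$ edge-disjoint copies except with probability $e^{-cM}$. We require $\eta\le c/2$ and take a union bound over the values of $V$. Outside an event of probability $o(1)$, the event in~\eqref{eq:few} then implies that $G'\cap S$ contains $\lceil cM\rceil$ edge-disjoint copies of $F_a$.

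Each of these copies has an edge whose colour $i$ under $\chi$ is not $a$. This colour belongs to $\mathcal I$, so by~\ref{L1} the edge lies in
\[
  N:=S\cap\bigcup_{i\in\mathcal I\setminus\{a\}}A_i.
\]
Therefore $G'$ contains $\lceil cM\rceil$ edge-disjoint copies of scarce subgraphs of $F_a$, each with an edge in $N$.

Let $\beta>0$. For a \emph{fixed} $N$ with $|N|\le\beta n^k$, the expected number of copies of scarce subgraphs in $G'$ that have an edge in $N$ is $O(\beta M)$. By Lemma~\ref{lem:disjoint}(ii), we can choose $\beta=\beta(c,K)$ so that $\lceil cM\rceil$ of them are edge-disjoint with probability at most $\exp(-(K\log r+2)M)$. The set $N$ is a function of $\mathbf A$. By~\ref{L3} and a union bound, the event in~\eqref{eq:few} therefore implies $|N|>\beta n^k$, outside an event of probability $o(1)$.

On the other hand, the definition of $S$ gives $\Ex^*[\,|N|\mid V]\le r\eta n^k$. If we also require $\eta\le\delta_1\beta/r$, then Markov's inequality proves~\eqref{eq:few}.
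\end{proof}

\section{Inserting a fixed hypergraph}

Fix a $k$-graph $B$ that splits, let $z:=\max\{v_B,v_{F_1},\dotsc,v_{F_r}\}$, and choose $t$ as in Section~\ref{sec:lists}. A $t$-set $Y$ is \emph{blocked} in $G$ if $G\cup B'$ is Ramsey for every copy $B'$ of $B$ in $K_Y$.

\begin{prop}\label{prop:insert}
Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $\mu>1$, or
\item $F_1=\dotsb=F_r=F$ is strictly $k$-balanced and has at least three edges.
\end{enumerate}
Let $G\sim\Gk(n,p)$ and let $Y$ be a $t$-set. Then
\[
  \Pr\big(s(G)\ge1/4\text{ and }Y\text{ is blocked}\big)\to0.
\]
\end{prop}

By symmetry, we may choose $Y$ uniformly at random. Fix $\delta>0$; we shall bound the probability by $O(\delta)+o(1)$. Choose $K$ so that $G$ has more than $KM$ marked edges with probability at most $\delta$, and let $\eta$ be given by Lemma~\ref{lem:two}. It remains to consider $K$-admissible $G$.

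\subsection{Proof in case (a)}

Call $Y$ \emph{clean} if $G\cap K_Y=\varnothing$ and, when $m>\mu$, there is no copy of a tight subgraph $J$ in $G\cup K_Y$ whose vertices in $Y$ induce a nonempty subgraph $J'$ that is not tight. The expected number of such copies is a bounded sum of terms
\[
  O\big(n^{v_J-v_{J'}}p^{e_J-e_{J'}}\big)=O\big(M/(n^{v_{J'}}p^{e_{J'}})\big)=o(1).
\]
Hence $Y$ is a.a.s.\ clean.

Fix a $K$-admissible $G$, put $T:=\binom tk$, and choose $\zeta$ and $\theta$ sufficiently small in terms of $\delta$ and $\eta^T$. Apply Lemma~\ref{lem:pinning}, under $\Pr^*$, to the array $X_f:=\{i\in\mathcal I:f\in A_i\}$. The resulting $V$ takes $\exp(O(n^{k-1}))$ values. As $\mu>1$, this is at most $e^{\eta M}$ for large $n$, so Lemma~\ref{lem:two} applies.

Let $\mathcal B_Y$ be the event that, for some $i\in\mathcal I$ and $J\in\cJ_i$, the $k$-graph $A_i\cap K_Y$ contains an $i$-closed copy of $J$. By~\ref{L2}, its probability averaged over $Y$ is $O(\zeta)$. By Markov's inequality, with probability at least $1-3\delta$ the pair $(V,Y)$ admits $Z$ and $C$ as in~\eqref{eq:hom} and also satisfies
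\[
  \operatorname{dep}\big((X_f)_{f\in K_Y}\mid V\big)\le\eta^T/4\qquad\text{and}\qquad\Pr^*(\mathcal B_Y\mid V)\le\eta^T/4.
\]
It suffices to show that a clean $Y$ belonging to such a pair is not blocked.

Prescribe a colour $\varphi(f)\in C$ for each $f$ in some subset of $K_Z$. Under the product of the conditional marginals, all the events $f\in A_{\varphi(f)}$ hold with probability at least $\eta^T$. The two displayed bounds therefore give:
\begin{equation}\label{eq:realise}
  \text{some outcome outside $\mathcal B_Y$ has $f\in A_{\varphi(f)}$ for all prescribed $f$.}
\end{equation}
If $m_k(F_i)<\mu$, then $F_i\in\cJ_i$ and every copy of $F_i$ is $i$-closed. Applying~\eqref{eq:realise} with constant $\varphi$ shows that $C$ contains no such colour $i$. Together with~\eqref{eq:hom}, this shows that there is a leading pair $(a,b)$ with $\{a,b\}\cap\mathcal I\subseteq C$.

Place $B$ in $Z$ and colour it with $a$ and $b$ so that neither colour contains a core of its own $k$-graph. Apply~\eqref{eq:realise} to the edges of $B$ whose colours belong to $\mathcal I$, and colour $G$ by the resulting $\sigma$. Suppose that this colouring of $G\cup B$ has a copy of $F_i$ in colour $i$. As $\sigma$ is good, the copy uses an edge of $B$.

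If $i\in\mathcal I$, then the part of the copy in $B$ is not a core, so it is a copy of a member of $\cJ_i$. It is $i$-closed and lies in $A_i\cap K_Y$, which is impossible outside $\mathcal B_Y$.

If $i\notin\mathcal I$, then $i=1$ and $m>\mu$. An edge of the copy that belongs to $B$ lies in a tight subgraph $J$ of the copy. As $Y$ is clean, the vertices of $J$ in $Y$ induce a tight subgraph, all of whose edges belong to $B$. This is a core of $F_1$ in colour $1$, again a contradiction. Thus $Y$ is not blocked.\qed

\subsection{Proof in case (b)}

Here $m=\mu$, all edges are marked, all colours are dominant, and $M=\Theta(n^kp)$. We have $n^{v_F}p^{e_F}=\Theta(M)$. By strict balancedness, every nonempty proper subgraph $J\subset F$, other than a single edge on $k$ vertices, satisfies
\begin{equation}\label{eq:strict}
  n^{v_J}p^{e_J}=\omega(M)\qquad\text{and hence}\qquad n^{v_F-v_J}p^{e_F-e_J}=o(1).
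\end{equation}

For $f\in K_Y$, a \emph{petal at $f$} is a set $D\subseteq G$ such that $f\notin D$ and $D\cup\{f\}$ is a copy of $F$ with no vertex in $Y\setminus f$. Let $E(Y)$ be the union of all petals at members of $K_Y$. The expected number of petals is $O(1)$, so we may fix $L$ with $\Pr(|E(Y)|>L)\le\delta$. Now call $Y$ \emph{clean} if:
\begin{itemize}
\item $G\cap K_Y=\varnothing$;
\item every copy of $F$ in $G\cup K_Y$ with edges in both parts consists of some $f\in K_Y$ and a petal at $f$;
\item distinct petals are edge-disjoint.
\end{itemize}
A.a.s.\ $Y$ is clean. For the second condition, apply~\eqref{eq:strict} to the subgraph induced by the vertices in $Y$. For the third, fix one petal and apply~\eqref{eq:strict} to the subgraph formed by the root $f$ of a second petal and the common edges.

Let $\cY$ be the family of clean $t$-sets with $|E(Y)|\le L$. For independent uniformly random $t$-sets $Y$ and $Y'$, put
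\[
  \Delta(G):=\Pr\big(Y,Y'\in\cY\text{ and }|E(Y)\cap E(Y')|\ge2\mid G\big).
\]

\begin{claim}\label{cl:delta}
$\Ex\,\Delta(G)=o(1/M)$.
\end{claim}

\begin{proof}
Two common edges lie in a union $\Gamma$ of one or two edge-disjoint petals of $Y$. The expected number of such unions is $O(1)$. We may thus fix $\Gamma$, condition on $\Gamma\subseteq G$, and bound the probability that $Y'$ is clean and $E(Y')$ contains two edges of $\Gamma$.

For a nonempty $J\subseteq\Gamma$, the expected number of petals of $Y'$ that meet $\Gamma$ exactly in $J$ is
\[
  O\big(n^{v_F-v_J}\cdot n^{-k}\cdot p^{e_F-1-e_J}\big)=O\big(n^{-v_J}p^{-e_J}\big).
\]
Here $n^{-k}$ accounts for the root lying in $Y'$. The count is zero unless $J$ is isomorphic to a proper subgraph of $F$. By~\eqref{eq:strict}, petals with at least two edges in $\Gamma$ therefore contribute $o(1/M)$.

Otherwise, $Y'$ has two edge-disjoint petals, each with exactly one edge in $\Gamma$. The expected number of choices for the first is $O(1/M)$. Fix it and $Y'$. The root of the second petal and its edge in $\Gamma$ form a subgraph $J$ with two edges, which is proper because $e_F\ge3$. The expected number of choices for the second petal is thus $O(n^{v_F-v_J}p^{e_F-2})=o(1)$.
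\end{proof}

By Claim~\ref{cl:delta} and Markov's inequality, it is enough to consider a $K$-admissible $G$ with $\Delta(G)=o(1/M)$. Fix such a $G$, take $\zeta=1$ in Lemma~\ref{lem:lists}, and choose $\theta\in(0,1)$ with $2\theta K\log r\le\eta$. Write $\sigma_Q$ for the restriction of $\sigma$ to $Q\subseteq G$. The idea of conditioning on a sparse random set to remove correlations is used in a related way by Kozma and Samotij~\cite{KS}.

\begin{claim}\label{cl:pin}
There is $P\subseteq G$ with $|P|\le2\theta KM$ such that, under $\Pr^*$ and for uniformly random $Y$,
\[
  \Ex\big[\mathbf 1_{Y\in\cY}\cdot\operatorname{dep}(\sigma_{E(Y)}\mid\sigma_P)\big]=o(1).
\]
\end{claim}

\begin{proof}
For $g\in G$, let $w_g$ be the probability that $Y\in\cY$ and $g\in E(Y)$. If $w_g>0$, let $D_g$ be distributed as $E(Y)\setminus\{g\}$ conditioned on this event, and let $\kappa_g$ be the probability that two independent samples $D_g,D_g'$ intersect. Then $\sum_gw_g^2\kappa_g\le L\Delta(G)$. By the Cauchy--Schwarz inequality,
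\begin{equation}\label{eq:kappa}
  \sum_gw_g\sqrt{\kappa_g}\le\sqrt{KM\cdot L\Delta(G)}=o(1).
\end{equation}

Let $P$ be a $\theta$-random subset of $G$, independent of everything else, and put $P_g:=P\setminus\{g\}$. The law of $P_g\cup D_g$ has density $Q\mapsto\Ex[\mathbf 1_{D_g\subseteq Q}\,\theta^{-|D_g|}]$ with respect to the law of $P_g$. The second moment of this density is
\[
  \Ex\big[\theta^{-|D_g\cap D_g'|}\big]\le1+\theta^{-L}\kappa_g.
\]
So the two laws are within total variation distance $\sqrt{\theta^{-L}\kappa_g}$. The conditional entropy $H(\sigma_g\mid\sigma_Q)$ lies in $[0,\log r]$ for every $Q$. Averaging over $P$ and $D_g$, we obtain
\[
  \Ex\,I(\sigma_g;\sigma_{D_g}\mid\sigma_P)
  \le\Ex\big[H(\sigma_g\mid\sigma_{P_g})-H(\sigma_g\mid\sigma_{P_g\cup D_g})\big]
  \le\log r\cdot\sqrt{\theta^{-L}\kappa_g}.
\]
Multiply by $w_g$ and sum over $g$. By~\eqref{eq:kappa} and~\eqref{eq:pinsker}, the expectation in the claim is $o(1)$ on average over $P$. Since $|P|\le2\theta KM$ with probability at least $1/2$, a suitable $P$ exists.
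\end{proof}

Let $V:=\sigma_P$, which takes at most $e^{\eta M}$ values, and put $\rho:=\eta/(re_F)$. Apply Lemma~\ref{lem:two} and Claim~\ref{cl:pin}. Apart from a fraction $\delta+o(1)$ of all $t$-sets, every $Y\in\cY$ has a value of $V$ for which~\eqref{eq:hom} holds and
\begin{equation}\label{eq:dep}
  \operatorname{dep}(\sigma_{E(Y)}\mid V)<\rho^L.
\end{equation}
We show that such a $Y$ is not blocked. Fix distinct $a,b\in C$, which exist by~\eqref{eq:hom}. Call a colour $j$ \emph{likely} for an edge $g$ if $\Pr^*(\sigma_g=j\mid V)\ge\rho$.

Let $D$ be a petal at some $f\in K_Z$. By~\ref{L2}, if $f\in A_a$, then $D$ is not entirely of colour $a$. As $a\in C_V(f)$, some edge $g\in D$ has a likely colour other than $a$. Similarly, some $g'\in D$ has a likely colour other than $b$. We may take $g\ne g'$. Indeed, if $g=g'$, then $D$ has another edge, as $|D|\ge2$. Its most probable colour is likely and differs from at least one of $a$ and $b$, so this edge can replace one of $g$ and $g'$.

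Prescribe these likely colours on $g$ and $g'$, for every such petal $D$. The petals are edge-disjoint, so the prescriptions are consistent, and they concern at most $L$ edges. By~\eqref{eq:dep}, some outcome $\sigma$ satisfies all of them. In this good colouring of $G$, no petal at a member of $K_Z$ is entirely of colour $a$ or entirely of colour $b$.

Place $B$ in $Z$ and colour it with $a$ and $b$ without a monochromatic $F$. Since $Y$ is clean, every copy of $F$ in $G\cup B$ lies in $G$, lies in $B$, or consists of an edge of $B$ and a petal at that edge. None of these is monochromatic, so $Y$ is not blocked.\qed

\section{Proof of Theorems~\ref{thm:sym} and~\ref{thm:asym}}

In both theorems, $\hat p=O(n^{-1/m})$ by Theorem~\ref{thm:one}. Assume that the threshold is not sharp. Below, $G\sim\Gk(n,p)$, and $s(G)$ is defined as in Section~\ref{sec:lists}. We shall use the following consequence of deleting edges at random:
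\begin{equation}\label{eq:thin}
  \Pr\big(B\subseteq\Gk(n,xp)\big)\ge x^{e_B}\,\Pr\big(B\subseteq\Gk(n,p)\big)\qquad\text{for }0<x\le1.
\end{equation}

\begin{lemma}\label{lem:booster}
There are a $k$-graph $B$, constants $\xi,\eps>0$, and a function $p=\Theta(\hat p)$ such that, for infinitely many $n$ and every fixed copy $B_0$ of $B$ in $K_{[n]}$,
\begin{equation}\label{eq:booster}
  \Pr(B\subseteq G)\ge\xi\qquad\text{and}\qquad\Pr\big(s(G)\ge1/2\text{ and }G\cup B_0\text{ is Ramsey}\big)\ge\xi.
\end{equation}
\end{lemma}

\begin{proof}
Let $P(p)$ be the probability that $\Gk(n,p)$ is Ramsey. There are $\alpha,\gamma>0$ and, for infinitely many $n$, some $p_1=\Theta(\hat p)$ such that $\alpha\le P\le1-\alpha$ on the interval $[p_1,(1+\gamma)p_1]$. Put $C:=2/\log(1+\gamma)$ and let $p$ maximise $P(p)-C\log p$ on this interval. Then $p\le p_1\sqrt{1+\gamma}$, and so
\[
  P\big((1+\eps)p\big)-P(p)\le C\eps\qquad\text{whenever }0<\eps\le\sqrt{1+\gamma}-1.
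\]
In particular, $pP'(p)\le C$, and Theorem~\ref{thm:bourgain} applies. Its boosters have boundedly many isomorphism types. After passing to a subsequence, we obtain $B$ and $\xi>0$ such that $\Pr(B\subseteq G)\ge\xi$ and
\[
  \Pr(G\text{ is not Ramsey and }G\cup B_0\text{ is Ramsey})\ge2\xi.
\]
The probability that $G$ is not Ramsey but $G\cup G'$ is Ramsey is at most $C\eps$. Hence the probability that $G$ is not Ramsey and $s(G)<1/2$ is at most $2C\eps$, which is at most $\xi$ for small $\eps$.
\end{proof}

From now on, $n$ runs through the sequence given by Lemma~\ref{lem:booster}.

\begin{lemma}\label{lem:harris}
For every fixed $t\ge v_B$ and every $t$-set $Y$, the probability that $s(G)\ge1/4$ and $Y$ is blocked is bounded away from zero.
\end{lemma}

\begin{proof}
Let $G_0$ consist of the edges of $G$ that are disjoint from $Y$, and put $s_0:=\Ex[s(G)\mid G_0]$. We first show that
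\begin{equation}\label{eq:insensitive}
  \Ex\big[(s(G)-s_0)^2\big]=o(1).
\end{equation}
The union $G\cup G'$ has edge probability $p':=p+(1-p)\eps p$. Let $\hat u(S)$, for $S\subseteq K_{[n]}$, be the coefficients of the indicator of not being Ramsey in the orthonormal $p'$-biased Fourier basis. A computation in one coordinate shows that the $p$-biased coefficients of $s$ are $\lambda^{|S|}\hat u(S)$, where
\[
  \lambda^2=(1-\eps p)p/p'\le1/(1+\eps/2).
\]
The left-hand side of~\eqref{eq:insensitive} is the sum of $\lambda^{2|S|}\hat u(S)^2$ over all $S$ with an edge meeting $Y$. By symmetry we may average over $Y$, which bounds this sum by $(kt/n)\max_{d\ge0}d\lambda^{2d}=o(1)$.

Given $G_0$, the events `$G\cup B'$ is Ramsey', for the copies $B'$ of $B$ in $K_Y$, are increasing in the remaining independent edges. Permutations of $Y$ fix $G_0$, so these events have a common conditional probability $\pi=\pi(G_0)$. By~\eqref{eq:booster} and~\eqref{eq:insensitive}, we have $\Ex[\pi\mathbf 1_{s_0\ge1/3}]\ge\xi/2$ for large $n$. There are at most $t!$ copies, so Harris's inequality~\cite{Harris} and convexity give
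\[
  \Pr(s_0\ge1/3\text{ and }Y\text{ is blocked})\ge\Ex\big[\pi^{t!}\mathbf 1_{s_0\ge1/3}\big]\ge(\xi/2)^{t!}.
\]
A second application of~\eqref{eq:insensitive} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
A $k$-graph that splits is not Ramsey, so $\hat p=\Theta(n^{-1/m})$. Put $c(n):=\hat pn^{1/m}$, and suppose that the threshold is not sharp. By~\eqref{eq:thin} and~\eqref{eq:booster}, $B$ appears in $\Gk(n,c_0n^{-1/m})$ with probability bounded away from zero. Splitting passes to subgraphs, so $B$ splits. Now Lemma~\ref{lem:harris} contradicts Proposition~\ref{prop:insert}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Suppose that the threshold is not sharp. By~\eqref{eq:thin} and~\eqref{eq:booster}, it suffices to show that $B\to(F,F)$. Assume otherwise. Then $B$ splits, since $F$ is its own only core. Passing to a subsequence, we may assume that either $p=\Theta(n^{-1/m})$ or $p=o(n^{-1/m})$. In the first case, Lemma~\ref{lem:harris} contradicts Proposition~\ref{prop:insert}(b).

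In the second case, a.a.s.\ $G$ has no edge inside $V(B_0)$. Consider a copy of $F$ with an edge in $B_0$ and an edge not inside $V(B_0)$, and let $J$ be the subgraph induced by its vertices in $V(B_0)$. Then $e_F-e_J\ge m(v_F-v_J)>0$, so the expected number of such copies in $G\cup B_0$ is a bounded sum of terms $O(n^{v_F-v_J}p^{e_F-e_J})=o(1)$. Thus a.a.s.\ any good colourings of $G$ and of $B_0$ combine to a good colouring of $G\cup B_0$. This contradicts~\eqref{eq:booster}, since $s(G)\ge1/2$ implies that $G$ is not Ramsey.

For the converse, let $r=2$ and let $B$ be as in the statement. By~\eqref{eq:thin}, the probability that $\Gk(n,\hat p/2)$ is Ramsey does not tend to zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In both cases, $F$ is strictly $k$-balanced and has at least three edges. Suppose that the threshold is not sharp, and let $B$ be given by Theorem~\ref{thm:sym}.

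In case~(i), $\Gk(n,cn^{-1/m})\nrightarrow(F,F)$ a.a.s.\ for some $c>0$, by~\cite{NPSS}. Since $\hat p=O(n^{-1/m})$, this is incompatible with~\eqref{eq:thin}.

In case~(ii), let $d$ be the degree of $F$ and let $B'\subseteq B$ be minimal with $B'\to(F,F)$. Its minimum degree is at least $2d-1$. Otherwise we could extend a good colouring to a vertex of smaller degree by using each colour at most $d-1$ times there. As $(d-1)(v_F-2k)>0$, we have
\[
  \frac{e_{B'}}{v_{B'}}\ge\frac{2d-1}{k}>\frac{dv_F-k}{k(v_F-k)}=m.
\]
Hence the expected number of copies of $B'$ in $\Gk(n,\hat p)$ tends to zero, a contradiction.
\end{proof}

\section{Concluding remarks}

We have not shown that $c(n)$ converges, and our argument gives no comparison between different values of $n$. For graphs, this question is raised in~\cite{FKSS,MNS}; see also~\cite[Problem~2.4]{Conlon}.

We also do not know whether Theorem~\ref{thm:asym} holds when $F_1$ is not $F_2$-balanced. Its proof relies on only $O(M)$ edges needing a colour other than $1$, which gives~\ref{L3}. The typed graphs of~\cite{MNS} overcome the corresponding difficulty for the $1$-statement by passing to a sparser subgraph. That device is not directly available here, because we must produce a good colouring of the whole of $G\cup B$.

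Finally, for $r\ge3$ the obstruction in Theorem~\ref{thm:sym} is Ramsey for two colours but not necessarily for $r$. It would be interesting to decide whether such a hypergraph can really prevent a sharp threshold in $r$ colours.

\begin{thebibliography}{99}
\bibitem{BMS} J.~Balogh, R.~Morris, and W.~Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{Bourgain} J.~Bourgain, Appendix to E.~Friedgut, Sharp thresholds of graph properties, and the $k$-SAT problem, \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{BHH} C.~Bowtell, R.~Hancock, and J.~Hyde, Proof of the Kohayakawa--Kreuter conjecture for the majority of cases, preprint, 2023.
\bibitem{CMSW} M.~Christoph, A.~Martinsson, R.~Steiner, and Y.~Wigderson, Resolution of the Kohayakawa--Kreuter conjecture, \emph{Proc. London Math. Soc.} 130 (2025).
\bibitem{Conlon} D.~Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.
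\bibitem{CG} D.~Conlon and W.~T. Gowers, Combinatorial theorems in sparse random sets, \emph{Ann. of Math.} 184 (2016).
\bibitem{CD} J.~T. Cox and R.~Durrett, Limit theorems for the spread of epidemics and forest fires, \emph{Stochastic Process. Appl.} 30 (1988).
\bibitem{ET} P.~Erd\H{o}s and P.~Tetali, Representations of integers as the sum of $k$ terms, \emph{Random Structures Algorithms} 1 (1990).
\bibitem{FHPS} E.~Friedgut, H.~H\`an, Y.~Person, and M.~Schacht, A sharp threshold for van der Waerden's theorem in random subsets, \emph{Discrete Anal.} (2016).
\bibitem{FK} E.~Friedgut and M.~Krivelevich, Sharp thresholds for certain Ramsey properties of random graphs, \emph{Random Structures Algorithms} 17 (2000).
\bibitem{FKSS} E.~Friedgut, E.~Kuperwasser, W.~Samotij, and M.~Schacht, Sharp thresholds for Ramsey properties, arXiv:2207.13982.
\bibitem{FRRT} E.~Friedgut, V.~R\"odl, A.~Ruci\'nski, and P.~Tetali, A sharp threshold for random graphs with a monochromatic triangle in every edge coloring, \emph{Mem. Amer. Math. Soc.} 179 (2006).
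\bibitem{FRS} E.~Friedgut, V.~R\"odl, and M.~Schacht, Ramsey properties of random discrete structures, \emph{Random Structures Algorithms} 37 (2010).
\bibitem{GNPSST} L.~Gugelmann, R.~Nenadov, Y.~Person, N.~\v{S}kori\'c, A.~Steger, and H.~Thomas, Symmetric and asymmetric Ramsey properties in random hypergraphs, \emph{Forum Math. Sigma} 5 (2017).
\bibitem{HHK} R.~Hancock, J.~Hyde, and M.~Kupperschmitt, Sharp asymmetric vertex-Ramsey properties of graphs, arXiv:2610.32677.
\bibitem{Harris} T.~E. Harris, A lower bound for the critical probability in a certain percolation process, \emph{Proc. Cambridge Philos. Soc.} 56 (1960).
\bibitem{JLR} S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{KK} Y.~Kohayakawa and B.~Kreuter, Threshold functions for asymmetric Ramsey properties involving cycles, \emph{Random Structures Algorithms} 11 (1997).
\bibitem{KS} G.~Kozma and W.~Samotij, Lower tails via relative entropy, \emph{Ann. Probab.} 51 (2023).
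\bibitem{KSW} E.~Kuperwasser, W.~Samotij, and Y.~Wigderson, On the Kohayakawa--Kreuter conjecture, arXiv:2307.16611.
\bibitem{Mon} A.~Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008).
\bibitem{MNS} F.~Mousset, R.~Nenadov, and W.~Samotij, Towards the Kohayakawa--Kreuter conjecture on asymmetric Ramsey properties, \emph{Combin. Probab. Comput.} 29 (2020).
\bibitem{NPSS} R.~Nenadov, Y.~Person, N.~\v{S}kori\'c, and A.~Steger, An algorithmic framework for obtaining lower bounds for random Ramsey problems, \emph{J. Combin. Theory Ser. B} 124 (2017).
\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem{RT} P.~Raghavendra and N.~Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. SODA} (2012).
\bibitem{RR} V.~R\"odl and A.~Ruci\'nski, Threshold functions for Ramsey properties, \emph{J. Amer. Math. Soc.} 8 (1995).
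\bibitem{ST} D.~Saxton and A.~Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015).
\bibitem{SS} M.~Schacht and F.~Schulenburg, Sharp thresholds for Ramsey properties of strictly balanced nearly bipartite graphs, \emph{Random Structures Algorithms} 52 (2018).
\end{thebibliography}

\end{document}
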